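\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\ind}{ind}

\title{Exotic polynomially convex balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq3$ we construct a polynomially convex domain in $\C^n$ which is diffeomorphic to the ball and whose strictly pseudoconvex boundary is an exotic contact sphere. Its completion is an exotic symplectic $\R^{2n}$ that embeds into the standard one. More generally, every smooth isotopy class of polynomially or rationally convex domains in $\C^n$, $n\geq3$, contains a domain which is not flexible.
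\end{abstract}

\maketitle

\section{Introduction}

\subsection{Polynomial convexity and flexibility}
A compact set $K\subset\C^n$ is \emph{polynomially convex} if for each $z\notin K$ there is a polynomial $P$ with $|P(z)|>\max_K|P|$. It is \emph{rationally convex} if the same holds with rational functions having no poles on $K$. Our \emph{domains} are compact connected manifolds with smooth boundary. As in \cite{CE15}, \emph{$i$-convex} means strictly plurisubharmonic for functions, and strictly pseudoconvex for domains in $\C^n$.

A defining $i$-convex Morse function makes an $i$-convex domain into a Weinstein domain, well defined up to Weinstein homotopy. Two Stein domains are \emph{deformation equivalent} if and only if their Weinstein structures are homotopic after a diffeomorphism \cite{CE12}. In that case the contact structures on their boundaries are isomorphic. We call a domain of dimension $2n\geq6$ \emph{flexible} if, after a Weinstein homotopy, its $n$-handles are attached along loose Legendrian links. Flexible structures are determined by their underlying almost complex structures. In particular, the round ball is the only flexible ball up to deformation equivalence.

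Cieliebak and Eliashberg determined which domains in $\C^n$, $n\geq 3$, are smoothly isotopic to rationally or polynomially convex ones. They showed that each such isotopy class has a flexible rationally, respectively polynomially, convex representative \cite[Theorems 1.2, 1.3 and 1.7]{CE15}. They conjectured that every polynomially convex $i$-convex domain is flexible, which would have reduced the classification of these domains to differential topology.

Murphy and Siegel \cite{MS18}, see also \cite{Si21}, found counterexamples. These are detected by deforming symplectic cohomology with a cohomology class of positive degree which does not extend to $\C^n$. The method needs such a class, and so it says nothing about the most basic case, that of the ball. On the other hand, the exotic Stein balls of Seidel--Smith \cite{SS05}, McLean \cite{Mc09} and Abouzaid--Seidel \cite{AS10b} have nonzero symplectic cohomology. By Viterbo's transfer map \cite{Vi99}, they are not deformation equivalent even to rationally convex domains.

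\subsection{Exotic polynomially convex domains}
Our first result shows that the conjecture fails for the ball itself.

\begin{theorem}\label{thm:ball}
For every $n\geq3$ there is a polynomially convex $i$-convex domain $W\subset\C^n$ which is diffeomorphic to the ball $B^{2n}$, but whose boundary is not contactomorphic to the standard contact sphere. In particular, $W$ is not deformation equivalent to the round ball.
\end{theorem}

The range of dimensions is optimal: by a theorem of Eliashberg, every Stein structure on $B^4$ is deformation equivalent to the standard one \cite[Chapter 16]{CE12}. Our second result shows that no topological hypothesis can rescue the conjecture.

\begin{theorem}\label{thm:all}
Every polynomially (resp.\ rationally) convex domain in $\C^n$, $n\geq3$, is smoothly isotopic to a polynomially (resp.\ rationally) convex $i$-convex domain whose boundary is not contactomorphic to the boundary of any flexible domain.
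\end{theorem}

Nemirovski asked whether every polynomially convex domain is \emph{subcritical}, that is, has a defining $i$-convex Morse function without critical points of index $n$; see \cite[Section 1.2]{CE15}. Subcritical domains are flexible, and an isotopy through $i$-convex domains is a Stein homotopy. So Theorem~\ref{thm:ball} gives

\begin{cor}
The polynomially convex ball $W$ of Theorem~\ref{thm:ball} is not subcritical. It is smoothly isotopic to the round ball, but not through $i$-convex domains.\qed
\end{cor}

\subsection{Symplectic topology of the examples}
Both theorems are deduced from the following statement, in which $\natural$ denotes the boundary connected sum.

\begin{theorem}\label{thm:Weinstein}
For every $n\geq3$ there is a Weinstein domain $W$ diffeomorphic to $B^{2n}$ with the following properties.
\begin{itemize}
\item[(a)] The standard ball is deformation equivalent to $W\cup A$, where $A$ is a smoothly trivial Weinstein cobordism with two critical points, of indices $n-1$ and $n$.
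\item[(b)] The completion of $W$ is not symplectomorphic to $(\C^n,\omega_\st)$.
\item[(c)] If $V$ is any $2n$-dimensional Weinstein domain with $c_1(V)=0$, then $\p(V\natural W)$ is not contactomorphic to the boundary of a flexible domain.
\end{itemize}
\end{theorem}

The completion of $W\cup A$ is symplectomorphic to $\C^n$, and the Liouville flow embeds the completion of $W$ into it. Taking $V=B^{2n}$ in (c), we obtain

\begin{cor}
Let $n\geq3$.
\begin{itemize}
\item[(a)] There is an exotic contact structure on $S^{2n-1}$ which embeds into $(\R^{2n},\omega_\st)$ as a hypersurface of restricted contact type. It has smoothly trivial Weinstein cobordisms both to and from the standard sphere.
\item[(b)] There is a complete Weinstein structure of finite type on $\R^{2n}$ which is not symplectomorphic to $(\R^{2n},\omega_\st)$, but is symplectomorphic to an open subset of it.\qed
\end{itemize}
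\end{cor}

We do not know whether the iterated sums $W\natural\cdots\natural W$ are pairwise distinct.

\subsection{Comparing two fillings}
Symplectic cohomology and the wrapped Fukaya category vanish for $W$, as does any invariant whose vanishing passes from the ball to its subdomains. We use instead the fact that $\p W$ has \emph{two} fillings which can be told apart from the outside.

We construct Lagrangian discs $\Delta_0,\Delta_1\subset B^{2n}$ with the same boundary, and a Lagrangian plane $C$ outside the ball whose Floer homology vanishes with $\Delta_0$ but not with $\Delta_1$. The exteriors of the two discs fill the same contact manifold. Attaching a handle along a small loose meridian makes both exteriors contractible, and this handle can be kept away from $C$. The result is a pair of fillings of a contact sphere such that exchanging them alters the Floer homology of two Lagrangians in their complement. A neck-stretching argument shows that this cannot happen for the boundary of a flexible domain. Finally, a theorem of Lazarev \cite{La20b} puts the first filling back into the standard ball.

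The discs are obtained by spinning a four-dimensional example modelled on the two fillings of the Legendrian knot $\overline{9_{46}}$; see Ekholm \cite{Ek16}, where higher-dimensional versions also appear, and \cite{CNS16}. The neck-stretching argument is a Lagrangian version of one used for symplectic homology in \cite{BO09,CO18,La20a}.

\section{Symplectic preliminaries}

\subsection{Weinstein domains and regular discs}
We refer to \cite[Chapters 11 and 12]{CE12} for Weinstein handles and homotopies, and write Weinstein structures as pairs $(\lambda,\phi)$ with $\lambda$ the Liouville form. We denote by $X\cup H_\Gamma$ the result of attaching an $n$-handle along a parametrized Legendrian sphere $\Gamma\subset\p X$.

Let $\wh Z$ be the completion of a Liouville domain $(Z,\lambda)$. The complement of the skeleton in $\wh Z$ is the symplectization $\R\times\p Z$. The \emph{shadow} of a subset of this complement is its projection to $\p Z$. A \emph{Liouville subdomain} of $\wh Z$ is a domain of codimension zero along whose boundary the Liouville field points outward. A Lagrangian $L$ is \emph{conical} wherever $\lambda|_L=0$. It is \emph{admissible} if it is exact, properly embedded, and conical outside a compact set.

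Let $\Delta$ be a Lagrangian disc in a Weinstein domain $(B,\lambda,\phi)$, conical near its boundary $\p\Delta\subset\p B$. Following Eliashberg, Ganatra and Lazarev \cite{EGL20}, we call $\Delta$ \emph{regular} if a Weinstein homotopy preserving these conditions makes the Liouville field tangent to $\Delta$. After enlarging $B$ in its completion, the homotopy can be taken fixed near $\p B$ and with Liouville forms $\lambda+df_t$. This follows from \cite[Proposition 11.8]{CE12} and Hamiltonian isotopy extension. Regular discs are exactly the cocores of $n$-handles:

\begin{prop}[{\cite[Section 2]{EGL20}}]\label{prop:cocore}
If $\Delta$ is regular, then the homotopy can be chosen to end at a structure whose highest critical point has index $n$ and unstable disc $\Delta$.
\end{prop}

Indeed, by \cite{EGL20} one can build $B$ from the standard pair $(B^{2n},\Delta)$ by attaching handles away from $\p\Delta$. In the standard pair, $\Delta$ is the cocore of an $n$-handle cancelling an $(n-1)$-handle, and this $n$-handle can be attached last.

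\subsection{Flexible handles}
By Murphy's $h$-principle \cite{Mu12}, \cite[Chapter 7]{CE12}, every formal Legendrian sphere in a contact manifold of dimension at least $5$ is formally isotopic to a loose Legendrian, which is unique up to Legendrian isotopy. Lazarev showed that a handle contains its flexible counterpart.

\begin{theorem}[Lazarev \cite{La20b}]\label{thm:Lazarev}
Let $X$ be a Weinstein domain of dimension $2n\geq6$, and let $S,\Gamma\subset\p X$ be formally isotopic Legendrian spheres with $\Gamma$ loose. Then $X\cup H_S$ is deformation equivalent to $(X\cup H_\Gamma)\cup A$, where $A$ is a smoothly trivial Weinstein cobordism with two critical points, of indices $n-1$ and $n$.
\end{theorem}

This is the decomposition into the flexibilization and a smoothly trivial cobordism of \cite[Theorem 1.5]{La20b}, applied to the cobordism $H_S$. That theorem is worded for domains. Its proof creates a cancelling pair of handles and slides the given $n$-handles over the new $n$-handle, so it applies unchanged to a cobordism and does not affect $X$. See also the $h$-principle for regular Lagrangians with loose negative end in \cite{La20c}.

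\subsection{Elementary Lagrangian cobordisms}
We use the following standard constructions in the symplectization $(\R\times J^1M,\,e^s\alpha)$, where $\alpha=dz-y\,dq$; see \cite{Ch10,EHK16,BST15}.
\begin{itemize}
\item[(C1)] The standard Legendrian unknot, whose front is a flying saucer (an eye if $\dim M=1$), bounds a Lagrangian disc. By scaling, the unknot and the disc can be placed over any given open set.
\item[(C2)] A Legendrian isotopy in an open set $O$ gives a Lagrangian concordance in $\R\times O$.
\item[(C3)] Let the front of a link $\Lambda\subset J^1\R=\R^3$ cross a rectangle $R$ in two horizontal segments. \emph{Pinching} replaces them by two cusps pointing at each other, and yields a link $\Lambda'$. There is an embedded Lagrangian $\Sigma$ which equals $\R\times\Lambda'$ for $s\leq0$ and $\R\times\Lambda$ for large $s$. It is conical except over a compact subset of $\Int R$, and its part over $R$ is a saddle-shaped disc.
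\end{itemize}
In (C3) the Liouville form vanishes near the boundary of the saddle, which is connected. Hence it has a compactly supported primitive on $\Sigma$.

We regard $\R\times\R^3$ as a subset of $\R\times S^3=\C^2\setminus0$. A Lagrangian surface in $\C^2$ obtained by stacking the pieces (C1)--(C3) is called \emph{decomposable}.

\begin{theorem}[Conway--Etnyre--Tosun \cite{CET21}]\label{thm:CET}
Decomposable Lagrangian discs in the standard $4$-ball are regular.
\end{theorem}

\section{Floer theoretic preliminaries}

\subsection{Lagrangian Floer homology}
Let $L,L'\subset\wh Z$ be admissible Lagrangians which are disjoint outside a compact set. We denote by $HF(L,L')$ their ungraded Floer homology over $\Z/2$, without any wrapping \cite{Fl88}. After a small perturbation, the complex is generated by $L\cap L'$. The differential counts holomorphic strips of index one, modulo translation, for a generic family $(J_t)_{t\in[0,1]}$ of compatible almost complex structures which is cylindrical at infinity. The homology is unchanged by compactly supported Hamiltonian isotopies of either Lagrangian, and by adding to $\lambda$ the differential of a compactly supported function.

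The strips are confined by the integrated maximum principle.

\begin{lemma}[{Abouzaid--Seidel \cite[Lemma 7.2]{AS10a}}]\label{lem:local}
Let $P\subset\wh Z$ be a Liouville subdomain with $L\cap L'\subset\Int P$. Suppose that on each of $L\setminus\Int P$ and $L'\setminus\Int P$ the form $\lambda$ has a primitive vanishing near $\p P$. If $J_t$ is cylindrical near $\p P$, then all Floer strips lie in $P$.
\end{lemma}

\subsection{Independence of the filling}
In a contact manifold of dimension $2n-1$ with $c_1=0$, the \emph{degree} of a nondegenerate contractible Reeb orbit is $|\gamma|=\mu_{CZ}(\gamma)+n-3$.

\begin{theorem}[{Lazarev \cite[Corollary 4.1]{La20a}}]\label{thm:ADC}
The boundary of a flexible domain with $c_1=0$ is \emph{asymptotically dynamically convex}. This means that there are contact forms $\alpha_1\geq\alpha_2\geq\cdots$ and numbers $E_k\to\infty$ such that all contractible Reeb orbits of $\alpha_k$ of action less than $E_k$ are nondegenerate and of positive degree.
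\end{theorem}

\begin{prop}\label{prop:independence}
For $j=0,1$ let $W_j\subset(\wh Z_j,\lambda_j)$ be Liouville subdomains of dimension $2n\geq6$ with connected boundary, such that $c_1(W_j)=0$ and $\pi_1(\p W_j)\to\pi_1(W_j)$ is injective. Let
\[
\Phi:\wh Z_0\setminus\Int W_0\longrightarrow\wh Z_1\setminus\Int W_1
\]
be a diffeomorphism with $\Phi^*\lambda_1=\lambda_0$. Suppose that
\begin{itemize}
\item[(a)] $\p W_0$ is asymptotically dynamically convex, or
\item[(b)] $\wh W_0$ is symplectomorphic to $(\C^n,\omega_\st)$.
\end{itemize}
Then $HF(L,L')\cong HF(\Phi(L),\Phi(L'))$ for all admissible Lagrangians $L,L'\subset\wh Z_0\setminus W_0$ which are disjoint outside a compact set.
\end{prop}

\begin{proof}
We may assume that $L$ and $L'$ are transverse. Write $\lambda_0|_L=dh$ and $\lambda_0|_{L'}=dh'$. In either manifold, the area of a Floer strip is a difference of two values of $h-h'$ on the finite set $L\cap L'$. Fix a bound $E$ for these differences.

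\smallskip
{\bf Step 1.} We first arrange that $\lambda_0|_{\p W_0}$ is nondegenerate and
\begin{equation}\label{eq:positive}
|\gamma|>0\quad\text{for all contractible Reeb orbits $\gamma$ of action at most $E$.}
\end{equation}
The backward Liouville flows extend $\Phi$ over the collars $(-\infty,0]\times\p W_j$, that is, to the complements of the skeleta of the $W_j$. So we may shrink $W_0$ and $W_1$ simultaneously inside these collars.

In case (a), rescale the forms $\alpha_k$ by a common constant so that $\alpha_1<\lambda_0|_{\p W_0}$, and choose $k$ with $E_k>E$. Move $\p W_0$ to the graph in the collar on which $\lambda_0$ induces a small nondegenerate perturbation of $\alpha_k$.

In case (b), the skeleton of $W_0$ lies in the interior of a symplectically embedded irrational ellipsoid in $\wh W_0$. The backward Liouville flow preserves the skeleton and rescales the symplectic form. It therefore produces such an ellipsoid $Q\subset\Int W_0$. Near the sphere $\p Q$, the standard Liouville form of $Q$ differs from $\lambda_0$ by $dg$, where $g$ can be taken compactly supported in the interior of the collar. Add $dg$ to $\lambda_0$ and $\Phi_*dg$ to $\lambda_1$. Replace $W_0$ by $Q$, and $W_1$ by the domain bounded by $\Phi(\p Q)$. All Reeb orbits now have degree at least $2n-2$.

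In both cases the topological hypotheses still hold.

\smallskip
{\bf Step 2.} Let $M$ be $\wh Z_0\setminus\Int W_0$ with a negative cylindrical end attached. Choose a family $J_t$ on $M$ which is cylindrical and independent of $t$ on this end and near $\p W_0$. Extend it over $W_0$, and via $\Phi$ over $W_1$, independently of $t$. Inserting a neck of length $m\in\mathbb N$ along $\p W_j$ gives families $J^m_j$ on $\wh Z_j$.

Every nonconstant strip, with or without punctures, passes through a fixed neighborhood of $L\cap L'$. By the usual transversality argument \cite{FHS95}, a generic choice of $J_t$ in that neighborhood makes all the following curves regular: the $J^m_j$-holomorphic strips for all $j$ and $m$, and the finite energy strips in $M$ with interior punctures asymptotic to Reeb orbits at the negative end.

We claim that for large $m$ no $J^m_j$-holomorphic strip of index one meets $W_j$. Otherwise, by SFT compactness \cite{BEHWZ03,CM05}, a sequence of such strips converges to a building whose top level lies in $M$ and has at least one negative puncture. By Lemma~\ref{lem:local} it has no positive punctures. By exactness and Stokes' theorem, it contains no nonconstant spheres or discs, punctured or not. Hence the top level is a chain of nonconstant strips $v_1,\dots,v_r$, $r\geq1$, with negative punctures at orbits $\gamma_1,\dots,\gamma_l$, $l\geq1$. The total action of these orbits is at most $E$.

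The domain of the building is a disc whose boundary stays in the top level. Thus each $\gamma_b$ is filled by a topological disc in the lower levels. So $\gamma_b$ is contractible in $W_j$, and hence in $\p W_j$. Since $c_1(W_j)=0$, this disc contributes $|\gamma_b|$ to the index, and
\[
1=\sum_{a=1}^r\ind(v_a)+\sum_{b=1}^l|\gamma_b|.
\]
Here $\ind(v_a)$ is the dimension of the space of parametrized strips near $v_a$, with the punctures free to move. It is at least $1$, because $v_a$ is regular and translations act freely. By \eqref{eq:positive} the right hand side is at least $2$. This contradiction proves the claim.

For large $m$, therefore, $\Phi$ identifies the two Floer complexes.
\end{proof}

\section{Two Lagrangian discs with a common boundary}

\subsection{A knot with two pinches}
Consider six horizontal strands in the $(x,z)$-plane, with positions numbered from the top. Let $\sigma_k$ denote a crossing of positions $k$ and $k+1$. The \emph{plat} of a word in the $\sigma_k$ is the front obtained by joining the positions $(1,2)$, $(3,4)$, $(5,6)$ by cusps at both ends. Put $a=\sigma_4\sigma_3^2\sigma_4$ and $b=\sigma_2\sigma_3^2\sigma_2$, and let $\Lambda\subset\R^3$ be the plat of
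\[
\sigma_2\sigma_4\,\sigma_3^2\,\sigma_2\sigma_4\,\sigma_3^2\,\sigma_2\sigma_4
\;=\;\sigma_2\,a\,b\,\sigma_4\;=\;\sigma_4\,b\,a\,\sigma_2 .
\]
The equalities use only that $\sigma_2$ and $\sigma_4$ commute. The word induces the permutation $(23)(45)$, so $\Lambda$ is a knot.

Choose disjoint rectangles $R_0,R_1$ which meet the front only in horizontal segments at positions $1$ and $2$. We place $R_0$ between the first and second occurrences of $\sigma_2$, and $R_1$ between the second and third. Let $\Lambda_j$ be the result of pinching $\Lambda$ in $R_j$.

\begin{lemma}\label{lem:knot}
Both $\Lambda_0$ and $\Lambda_1$ are Legendrian isotopic to the standard two-component unlink. The two segments in $R_0$ lie on different components of $\Lambda_1$.
\end{lemma}

\begin{proof}
In $\Lambda_0$, the top left cusp, the first $\sigma_2$ and the new right cusp form a swallowtail. Removing it by the first Legendrian Reidemeister move leaves the plat of $ab\sigma_4$. In the initial word $a$, one strand crosses both branches of the left cusp $(3,4)$ and then crosses back. Sliding this cusp through the strand twice, by the second Reidemeister move, deletes $a$. The same two moves then delete $b$. The plat of $\sigma_4$ consists of two disjoint eyes, one of which carries a swallowtail. So $\Lambda_0$ is the standard unlink. Working from the right, we reduce $\Lambda_1$ in the same way to the plat of $\sigma_4ba$, and then to that of $\sigma_4$.

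Now follow $\Lambda_1$ to the left from the upper segment in $R_0$. It turns at the top left cusp, moves to position $3$ at the first $\sigma_2$, and is again in position $3$ after $\sigma_3^2$. It moves to position $2$ at the second $\sigma_2$, turns at the new cusp in $R_1$, and closes up along position $1$. This component does not contain the lower segment in $R_0$.
\end{proof}

\subsection{The discs and a test Lagrangian}

\begin{prop}\label{prop:discs}
For every $n\geq3$ there are a Weinstein domain $(B,\lambda,\phi)$ deformation equivalent to the standard $B^{2n}$, and admissible Lagrangians $L_0,L_1,C\subset\wh B$ diffeomorphic to $\R^n$, with the following properties.
\begin{itemize}
\item[(i)] Near $\wh B\setminus\Int B$ all three are conical, $L_0=L_1$, and $C\cap L_j=\emptyset$.
\item[(ii)] The sets $\Delta_j=L_j\cap B$ are discs, there is a diffeomorphism $\Delta_0\to\Delta_1$ equal to the identity near the boundary, and $\Delta_0$ is regular.
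\item[(iii)] $C$ is disjoint from the skeleton, and its shadow is a compact set which does not contain all of $\p\Delta_0$.
\item[(iv)] $HF(L_0,C)=0$ and $HF(L_1,C)\neq0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $T=S^{n-2}$, identified with the zero section of $T^*T$. The product Liouville manifold $\C^2\times T^*T$ contains the symplectization of
\[
\R^3\times T^*T=J^1(\R\times T).
\]
We use coordinates $(q,y,z)$ on this jet space, with $q\in\R\times T$, and $s$ for the symplectization coordinate. Only a compact part of $\R^3$ will be used. Extending the contact form from this part to $S^3$, we may regard $s$ as a function on $\C^2\setminus0$ with star-shaped level sets.

Draw the front so that $R_0=[-1,1]\times[-2,2]$, the two segments are at heights $z=\pm1$, and $[-1,1]\times[-3,3]$ meets neither $R_1$ nor any other part of the front. Choose $\delta\in(0,1)$ such that the front of $\Lambda_0$ misses $[-\delta,\delta]\times[-3,3]$. Let $\beta\subset(-\delta,\delta)\times T$ be a small open ball, and set
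\[
O=\{(q,y,z)\mid q\in\beta,\ |z|<3\}.
\]
This contractible open set misses $\Lambda_0\times T$. It meets $\Lambda_1\times T$ in the two sheets $\Pi_\pm=\{y=0,\ z=\pm1\}$. Let $\Sigma_j$ be the saddle cobordism (C3) from $\Lambda_j$ to $\Lambda$. There is a constant $\kappa>0$ such that
\begin{equation}\label{eq:box}
|z|\leq2\ \text{ and }\ |y|\leq\kappa\qquad\text{on }(\Sigma_0\times T)\cap(\R\times O).
\end{equation}

\smallskip
{\bf Step 1. The test Lagrangian.}
Begin with a small flying saucer in $O\cap\{z<-2\}$, which bounds a Lagrangian disc over this set by (C1). Raise the middle of its upper sheet into a thin spike with a single nondegenerate maximum. Continue until the tip lies in $\{2<z<3\}$, and make the spike so thin that $|y|>\kappa$ wherever $|z|\leq2$. This is a Legendrian isotopy in $O$; call its end $K$. By (C2), $K$ is the positive end of an admissible Lagrangian plane $C\subset\R\times O$. After a translation in $s$, we may assume that $C$ is conical for $s\geq-1$. Fix $r>1$ with $C\subset\{s>-r\}$.

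The trace of the isotopy meets each sheet $\Pi_\pm$ exactly once, and transversely, when the tip passes the height $\pm1$. The sheets are closed in the contractible set $O$, so any two discs in $O$ bounded by $K$ have the same intersection number with them. Hence
\begin{equation}\label{eq:odd}
C\cdot(\R\times\Pi_+)\equiv C\cdot(\R\times\Pi_-)\equiv1\pmod 2 .
\end{equation}
Since $K$ misses the sheets, all these intersections lie in $\{s<-1\}$.

\smallskip
{\bf Step 2. The surfaces.}
By Lemma~\ref{lem:knot}, (C1) and (C2), the link $\Lambda_j$ is the positive end of a pair $F_j$ of disjoint Lagrangian planes in $\R\times\R^3$. Translate $F_j$ downward until it is conical for $s\geq-r$. Let $D_j\subset\C^2$ equal $F_j$ for $s\leq0$ and $\Sigma_j$ for $s\geq0$. As $\Lambda$ is connected, the saddle joins the two components of $F_j$. Thus $D_j$ is a decomposable Lagrangian plane with end $\Lambda$.

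We have
\begin{equation}\label{eq:disjoint}
C\cap(D_0\times T)=\emptyset .
\end{equation}
For $-r<s\leq0$ this holds because $\Lambda_0\times T$ misses $O$. For $s\geq0$ it follows from \eqref{eq:box} and the choice of $K$. On the other hand, over $O$ and for $s>-r$, the Lagrangian $D_1\times T$ equals $\R\times(\Pi_+\cup\Pi_-)$.

\smallskip
{\bf Step 3. The ball and the discs.}
Let $P$ be a large sublevel set of the sum of the squared norms on $\C^2\times T^*T$. Both $D_0\times T$ and $D_1\times T$ meet $\p P$ in the Legendrian $\Lambda\times T$. Choose a point $e\in\Lambda$ outside the two rectangles. Attach a Weinstein $(n-1)$-handle to $P$ along the isotropic sphere $\{e\}\times T$, framed by $T_e\Lambda$, with attaching region disjoint from the shadow of $C$. Call the result $B$.

After the usual perturbation of its Morse--Bott minimum $\{0\}\times T$, the domain $P$ has two critical points, of indices $0$ and $n-2$. The unstable manifold of the second is the product of $\C^2$ with a cotangent fibre. It meets $\{e\}\times T$ transversely in one point. By the cancellation theorem \cite[Theorem 12.22]{CE12}, $B$ is deformation equivalent to the standard ball.

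The new handle contains a conical Lagrangian $D^{n-1}\times D^1$, which we attach along a neighborhood of $\{e\}\times T$ in $\Lambda\times T$, as in \cite{EGL20}. Set
\[
\Delta_j=\bigl((D_j\times T)\cap P\bigr)\cup(D^{n-1}\times D^1),
\]
and let $L_j$ be its conical extension to $\wh B$. The manifold $\Delta_j$ is $D^2\times S^{n-2}$ with a cancelling handle, so it is an $n$-disc. A diffeomorphism $D_0\to D_1$ which is the identity near infinity induces the diffeomorphism required in (ii).

By Theorem~\ref{thm:CET}, a compactly supported Weinstein homotopy of $\C^2$ makes the Liouville field tangent to $D_0$. Its product with $T^*T$ makes the Liouville field tangent to $D_0\times T$. The critical spheres of the product can be made Morse by adding to the Liouville form the differential of a function that vanishes on $\C^2\times T$, and this preserves the tangency. For $P$ large the homotopy is constant near $\Lambda\times T\subset\p P$, so it extends over the handle. Hence $\Delta_0$ is regular. This proves (ii), while (i) and (iii) hold by construction.

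\smallskip
{\bf Step 4. Floer homology.}
By \eqref{eq:disjoint}, $L_0$ and $C$ are disjoint, so $HF(L_0,C)=0$.

For $L_1$, let $P_-$ be the Liouville subdomain obtained by rounding the corners of the product of the star-shaped ball $\{s\leq-\frac12\}\subset\C^2$ with a large disc bundle in $T^*T$. It contains $L_1\cap C$ in its interior. Outside $P_-$ the Lagrangian $C$ is conical, and $L_1$ is conical except along the product of the saddle with $T$, where $\lambda$ has a compactly supported primitive. By Lemma~\ref{lem:local}, all Floer strips lie in $P_-$.

Now $L_1\cap P_-=(F_1\times T)\cap P_-$ has two components. The boundary of a strip cannot pass from one to the other, so the Floer complex is a direct sum of two complexes. By Lemma~\ref{lem:knot}, the sheets $\Pi_+$ and $\Pi_-$ belong to different components. By \eqref{eq:odd}, each summand has odd dimension, and therefore nonzero homology.
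\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:Weinstein}]
We use the notation of Proposition~\ref{prop:discs}. Its conclusions persist when $B$ is enlarged in its completion.

\smallskip
{\bf Step 1. The two exteriors.}
By Proposition~\ref{prop:cocore}, there is a Weinstein structure on $B$, homotopic to the given one, whose highest critical point has unstable disc $\Delta_0$. Its Liouville form is $\lambda_0=\lambda+df_0$, with $f_0$ supported in $\Int B$. Thus $B=X\cup H_S$ for a sublevel set $X$ and a Legendrian sphere $S\subset\p X$. The Liouville flow of $\lambda_0$ gives identifications
\begin{equation}\label{eq:flow}
\wh X\cong\wh B\setminus L_0,\qquad \p X\setminus S\cong\p B\setminus\p\Delta_0 ,
\end{equation}
the second of which is a contactomorphism.

By (i), (ii) and the Lagrangian neighborhood theorem, there is a symplectomorphism $\Phi:N_0\to N_1$ between simply connected open neighborhoods $N_j$ of $L_j\cup(\wh B\setminus\Int B)$, which sends $L_0$ to $L_1$ and is the identity near $\wh B\setminus\Int B$. After shrinking the neighborhoods, $\Phi_*\lambda_0$ extends to a form $\lambda_1=\lambda+df_1$ on $\wh B$, with $f_1$ supported in $\Int B$.

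The set $\wh B\setminus N_0$ is a compact subset of $\Int B\setminus\Delta_0$. By \eqref{eq:flow}, we can push $\p X$ forward along the flow of $\lambda_0$, by a time depending on the point, until
\[
\wh B\setminus N_0\ \subset\ \Int X,\qquad X\ \subset\ \Int B\setminus\Delta_0 .
\]
This does not change the deformation class of $X$. Put $X_1=\wh B\setminus\Phi(\wh B\setminus X)$. It is a Liouville subdomain of $(\wh B,\lambda_1)$ with boundary $\Phi(\p X)$.

The map $\Phi$ identifies $\wh B\setminus(L_1\cup\Int X_1)$ with $\wh B\setminus(L_0\cup\Int X)\cong[0,\infty)\times\p X$. Hence $X_1$ is homotopy equivalent to $\wh B\setminus L_1$. Since $L_1$ has codimension $n\geq3$, this space is simply connected. It has the homology of $S^{n-1}$, generated by a meridian of $L_1$.

\smallskip
{\bf Step 2. The domain $W$.}
By (iii), there is a small open ball $G\subset\p B$, centered at a point of $\p\Delta_0$, whose closure misses the shadow of $C$. Under \eqref{eq:flow}, a parallel copy of $S$ in the framing of the handle corresponds to a meridian of $\p\Delta_0$. So $S$ is smoothly isotopic in $\p X$ to a meridian lying in $G\setminus\p\Delta_0$. Carry the formal Legendrian structure of $S$ along this isotopy, and apply Murphy's $h$-principle in $G\setminus\p\Delta_0$. We obtain a loose Legendrian meridian
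\[
\Gamma\subset G\setminus\p\Delta_0
\]
which, regarded as a sphere in $\p X$, is formally isotopic to $S$. Define
\[
W=X\cup H_\Gamma .
\]
As $\Gamma$ and $S$ are formally isotopic, $W$ is diffeomorphic to $B$. Theorem~\ref{thm:Lazarev} gives (a).

\smallskip
{\bf Step 3. The second filling.}
Let $V$ be as in (c); for (b) take $V=B^{2n}$. Form $Z$ from $B\sqcup V$ by attaching an $n$-handle along $\Gamma\subset\p B$, and a $1$-handle joining $\p B$ to $\p V$. We choose both attaching regions in $\p B$ inside $G\setminus\p\Delta_0$. Then $L_0$, $L_1$ and $C$ are admissible Lagrangians in $\wh Z$. By Lemma~\ref{lem:local} applied to $B$, their Floer homologies in $\wh Z$ are still given by (iv). The forms $\lambda,\lambda_0,\lambda_1$ extend to $\wh Z$ and agree outside $B$, and $\Phi$ extends by the identity.

Move $C$ by the Liouville flow of $\lambda$ until it is disjoint from $B$. This is possible by (iii), and it takes place over the shadow of $C$, away from the new handles. Call the result $C'$. The isotopy is constant near infinity and $H^1_c(C;\R)=0$, so it is induced by a compactly supported Hamiltonian isotopy. Thus in $\wh Z$ we have
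\begin{equation}\label{eq:different}
HF(L_0,C')=0,\qquad HF(L_1,C')\neq0 .
\end{equation}

For $\lambda_0$, the stable discs of the two new critical points descend to $\p X$ and $\p V$. They avoid $L_0$, which is invariant under the flow, and they avoid $C'$. The union of $X$, $V$ and these discs therefore has a neighborhood $W_0$, disjoint from $L_0\cup C'$, which is a Liouville subdomain of $(\wh Z,\lambda_0)$ deformation equivalent to $V\natural W$. As $X\subset W_0$, the map $\Phi$ is defined on $\wh Z\setminus\Int W_0$. Put
\[
W_1=\wh Z\setminus\Phi(\wh Z\setminus W_0).
\]
This is a Liouville subdomain of $(\wh Z,\lambda_1)$. It is the boundary connected sum of $V$ with the manifold obtained from $X_1$ by attaching an $n$-handle along a meridian of $L_1$. By Step 1, the latter manifold is contractible; its boundary is diffeomorphic to the sphere $\p W$.

Consequently, for $j=0,1$ the inclusion $V\subset W_j$ is a homotopy equivalence, and $c_1(W_j)=0$. Moreover $\pi_1(\p W_j)\to\pi_1(W_j)$ is the map $\pi_1(\p V)\to\pi_1(V)$, which is an isomorphism since $n\geq3$.

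\smallskip
{\bf Step 4. Conclusion.}
We have $\Phi(L_0)=L_1$ and $\Phi(C')=C'$. By \eqref{eq:different}, neither hypothesis (a) nor hypothesis (b) of Proposition~\ref{prop:independence} can hold for $W_0$. For $V=B^{2n}$ this proves part (b) of the theorem.

Suppose that $\p(V\natural W)$ were contactomorphic to $\p F$ with $F$ flexible. Since $H^2(F,\p F)\cong H_{2n-2}(F)=0$, the restriction $H^2(F)\to H^2(\p F)$ is injective, and so $c_1(F)=0$. By Theorem~\ref{thm:ADC}, $\p W_0$ would be asymptotically dynamically convex. This contradiction proves (c).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:ball} and~\ref{thm:all}]
Theorem~\ref{thm:ball} is Theorem~\ref{thm:all} applied to the round ball. For Theorem~\ref{thm:all}, the results of \cite{CE15} quoted in the introduction allow us to start with a flexible $i$-convex domain $U\subset\C^n$ which is polynomially (resp.\ rationally) convex. Let $V$ be the associated Weinstein domain. It has $c_1(V)=0$.

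By Theorem~\ref{thm:Weinstein}(a), $V\simeq V\natural B^{2n}$ is deformation equivalent to $V\natural(W\cup A)$. The cobordism $A$ has no local minima, so a generic foot of the $1$-handle flows down to $\p W$. We can therefore attach this handle before $A$. We obtain a Weinstein structure on $U$, homotopic to $V$, which has $V\natural W$ as a sublevel set with smoothly trivial complementary cobordism.

We now argue as in the proof of \cite[Theorem 1.5(c)]{CE15}. By \cite[Theorem 15.3]{CE12}, a Weinstein homotopy starting at a Stein structure is realized, up to a diffeotopy, target reparametrization and a homotopy with fixed functions, by plurisubharmonic functions for the \emph{same} complex structure. Apply this to the completed homotopy on the Stein manifold $\Int U$. It yields an exhausting $i$-convex function on $\Int U$ with a regular sublevel set $U'$ which is smoothly isotopic to $U$ and deformation equivalent to $V\natural W$. By Theorem~\ref{thm:Weinstein}(c), $\p U'$ is not contactomorphic to the boundary of a flexible domain.

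It remains to check the convexity of $U'$. Let $U''\subset\Int U$ be a sublevel set of a defining $i$-convex function of $U$ which contains $U'$. Sublevel sets of exhausting plurisubharmonic functions on a Stein manifold are convex with respect to its holomorphic functions. Hence $U''$ is convex with respect to the functions holomorphic near $U$, and $U'$ is convex with respect to those holomorphic near $U''$. By the Oka--Weil theorem and its rational version \cite{St07}, first $U''$ and then $U'$ is polynomially (resp.\ rationally) convex.
\end{proof}

\end{document}
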